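\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Fact}[theorem]{Fact}
\newtheorem{RHP}[theorem]{RHP}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\KK}{\mathrm K}
\newcommand{\EE}{\mathrm E}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Stability and Long-Time Dynamics of Perturbed Periodic Waves\\
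of the Focusing Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine which states the periodic focusing nonlinear Schr\"odinger equation can reach from
arbitrarily small perturbations of a given initial datum. For every $u_0\in H^s(\T)$,
$s=0,1,2,\dots$, they are exactly the potentials with the same Floquet discriminant as $u_0$,
and a generic small perturbation passes close to all of them. Nothing is assumed about the size or
the spectrum of $u_0$. It follows that the highest wave produced by small perturbations equals the sum
of the imaginary parts of the periodic eigenvalues in the upper half-plane, and that a finite-gap torus is
stable if and only if it has no multiple non-real periodic eigenvalue. This decides the orbital stability of
every elliptic travelling wave under every class of subharmonic perturbations. In particular, the cnoidal
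wave is orbitally stable under perturbations of its own period if and only if its modulus is at most
$k^*\approx0.9089$, although it is spectrally stable for every modulus.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the fate, over unlimited time, of small perturbations of spatially periodic
solutions of the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
\ii u_t+\tfrac12u_{xx}+|u|^2u=0 .
\end{equation}
We use the Lax pair of Zakharov and Shabat \cite{ZS} in the form $W_x=\mathcal LW$, $W_t=\mathcal BW$, where
\begin{equation}\label{lax}
\mathcal L(u,z)=-\ii z\sigma_3+U,\qquad
\mathcal B(u,z)=z\mathcal L+\tfrac{\ii}{2}\sigma_3\bigl(|u|^2+U_x\bigr),\qquad
U=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix}.
\end{equation}
The basic examples are the elliptic travelling waves. Up to the symmetries of \eqref{nls} they are
\begin{equation}\label{ell}
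u_e=\e^{-\ii\omega t}\psi(x),\qquad |\psi|^2=b-k^2\operatorname{sn}^2(x,k),\qquad
\omega=\tfrac12(1+k^2-3b),
\end{equation}
with $0<k<1$ and $k^2\le b\le1$. The case $b=1$ is the dnoidal wave, and $b=k^2$ is the cnoidal wave
$\psi=k\operatorname{cn}(x,k)$. Let $\KK$ and $\EE$ be the complete elliptic integrals of modulus $k$.
Then $\psi(x+2\KK)=\e^{\ii\alpha}\psi(x)$ for some real $\alpha$. A perturbation $w$ is called
\emph{$n$-subharmonic} if $w(x+2n\KK)=\e^{\ii n\alpha}w(x)$. For the cnoidal wave, $n=2$ means
perturbations of the same period as the wave.

Grava, Jenkins, Zhang and Zhang \cite{GJZZ1,GJZZ2} built an inverse scattering transform for data that tend to
elliptic waves at infinity. Their motivation is that these waves are unstable, and that it is not known what
becomes of their unstable perturbations over long times. We answer this question for periodic perturbations,
and we allow the background to be any periodic function. Localized perturbations on the line are not treated here.

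Much is known about the stability of \eqref{ell}. For $n=1$, orbital stability was obtained by Gallay and
Haragus \cite{GH} under a non-degeneracy condition; see also \cite{An,GLT}. Deconinck and Segal \cite{DS}
computed the spectrum of the linearized equation. Deconinck and Upsal \cite{DU} proved orbital stability for almost
all spectrally stable waves, leaving out borderline parameters. The cnoidal wave is spectrally stable
for $n=2$ and all $k$ \cite{DS,DU}. Its orbital stability in this class goes back to \cite{An} and is listed as an
open problem in \cite{LMNP}.

For general periodic data, the known results describe invariant sets. Finite-gap solutions fill tori
\cite{IK,Pr,BBEIM}. A non-real double eigenvalue with positive growth rate produces homoclinic orbits
\cite{EFM,LM}, and the resulting recurrence near the plane wave is analysed in \cite{GSa}. Schmidt \cite{Sch}
described the isospectral sets of smooth potentials as finite unions of groups. Kappeler and Topalov \cite{KT}
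constructed action-angle variables near potentials with simple spectrum, and showed that their isospectral sets
are stable. Conservation of the spectrum restricts where a perturbed solution may go. We prove that there is no
other restriction.

\paragraph{Notational conventions.}
We write $\T=\R/\Z$ and $H^s=H^s(\T;\C)$, where $s\ge0$ is always an integer; $\|\cdot\|$ is the $L^2$ norm.
The Pauli matrices are $\sigma_j$, and $\C^+$ is the upper half-plane. We put $f^*(z)=\overline{f(\bar z)}$ for scalar
functions and $A^\sharp(z)=A(\bar z)^\dagger$ for matrices. A function with $f^*=f$ is called real. A prime is a
derivative in $z$.

\subsection{Statement of the results}

Equation \eqref{nls} defines a continuous global flow $S_t$ on each $H^s$ \cite{Bo}. Other periods, and the
twisted boundary conditions above, reduce to this case by scaling and a Galilean transformation.
For $w\in L^2$ let $Y(x,z)$ solve $Y_x=\mathcal L(w,z)Y$, $Y(0,z)=I$, and set
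\[
M(z;w)=Y(1,z),\qquad \Delta(z;w)=\tfrac12\operatorname{tr}M,\qquad F(z;w)=1-\Delta^2 .
\]
The \emph{periodic eigenvalues} of $w$ are the zeros of $F$, counted with multiplicity. The discriminant $\Delta$ is
conserved, so the orbit of $w$ lies in the isospectral set
\[
\Iso(w)=\{v\in L^2:\ \Delta(\cdot\,;v)=\Delta(\cdot\,;w)\}.
\]
Let $\Lim(w)$ be the set of limit points of $S_tw$ in $H^s$ as $t\to+\infty$.

\begin{theorem}\label{main}
Fix $s\ge0$.
\begin{enumerate}
\item For every $w\in H^s$, the set $\Iso(w)$ is a compact connected subset of $H^s$. It depends continuously
on $w\in H^s$ in the Hausdorff metric.
\item There is a dense $G_\delta$ set $\mathcal G\subset H^s$, containing a dense set of smooth finite-gap potentials,
such that $\Lim(w)=\Iso(w)$ for all $w\in\mathcal G$.
\end{enumerate}
Hence, for every $u_0\in H^s$, we have $\Lim(w)\to\Iso(u_0)$ as $w\to u_0$ in $\mathcal G$.
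\end{theorem}

A compact invariant set $\mathcal K\subset H^s$ is \emph{stable} if $\sup_{t\ge0}\dist(S_tw,\mathcal K)\to0$ as
$\dist(w,\mathcal K)\to0$.

\begin{corollary}\label{cor}
Fix $s\ge0$.
\begin{enumerate}
\item Let $u_0,u_1\in H^s$. There exist $w_\ell\to u_0$ and $t_\ell\to+\infty$ with $S_{t_\ell}w_\ell\to u_1$ if and only
if $u_0$ and $u_1$ are isospectral.
\item Every continuous conserved quantity on $H^s$ is a function of $\Delta$.
\item A compact invariant set is stable if and only if it is a union of isospectral sets.
\end{enumerate}
\end{corollary}

The second result gives the height of the rogue waves that small perturbations create. Let
\[
\Lambda(w)=\sum_{F(\lambda;w)=0,\ \Im\lambda>0}\Im\lambda .
\]

\begin{theorem}\label{amp}
Let $s\ge1$. Then $\Lambda$ is finite and continuous on $H^s$, and $\|S_tw\|_{L^\infty}\le\Lambda(w)$ for all $w\in H^s$ and all $t$.
If $w\in\mathcal G$, then $\limsup_{t\to+\infty}\|S_tw\|_{L^\infty}=\Lambda(w)$. In particular, for every $u_0\in H^s$,
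\[
\lim_{\delta\to0}\ \sup_{\|w-u_0\|_{H^s}<\delta}\ \sup_{t\ge0}\|S_tw\|_{L^\infty}=\Lambda(u_0).
\]
\end{theorem}

For a constant $u_0=a>0$ this height is $a+2\sum_{1\le n<a/\pi}\sqrt{a^2-\pi^2n^2}$.

Next we turn to finite-gap tori, whose definition is recalled in Section~\ref{s:fg}.

\begin{theorem}\label{fg}
Let $\mathcal X$ be a torus of $1$-periodic finite-gap potentials of any genus. If all its non-real periodic
eigenvalues are simple, then $\mathcal X$ is stable in every $H^s$. Otherwise there is $\varepsilon_0>0$ with the following
property: for every $s$, every $H^s$-neighbourhood of every point of $\mathcal X$ contains a smooth $w$ such that
$\limsup_{t\to+\infty}\dist_{L^2}(S_tw,\mathcal X)\ge\varepsilon_0$.
\end{theorem}

In genus one the torus is the orbit of the wave under translations and phase rotations, so its stability is orbital
stability in the usual sense. The quasi-momentum $p$ of the wave \eqref{ell} satisfies \cite{DU,GJZZ1}
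\begin{equation}\label{dp}
\dd p=\frac{z^2-\nu^2}{\sqrt{Q(z)}}\,\dd z,\qquad
Q=\prod_{j=1}^2(z-z_j)(z-\bar z_j),\qquad
\nu^2=\frac{2\EE-(1+b-k^2)\KK}{4\KK},
\end{equation}
where, up to the reflection $z\mapsto-\bar z$,
$z_{1,2}=\frac12\bigl[\mp\sqrt{1-b}+\ii\bigl(\sqrt b\mp\sqrt{b-k^2}\bigr)\bigr]$.
Let $\Sigma^+=\{z\in\C^+:\Im p(z)=0\}$ be the upper part of the Lax spectrum.

\begin{theorem}\label{elliptic}
Consider the wave \eqref{ell} under $n$-subharmonic perturbations, in any $H^s$.
\begin{enumerate}
\item If $\nu^2<0$, the wave is orbitally stable if and only if $n=1$.
\item If $\nu^2\ge0$, then $\Sigma^+$ consists of two arcs $\Sigma_1,\Sigma_2$, and the wave is orbitally stable if and
only if $2n\KK\max_j\int_{\Sigma_j}|\dd p|\le\pi$.
\item In particular, the cnoidal wave is orbitally stable under perturbations of its own period $4\KK$ if and only if
$2\EE\ge\KK$, that is, $k\le k^*\approx0.9089$.
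\end{enumerate}
\end{theorem}

\begin{remark}
The case $\nu^2<0$ is the spectral configuration studied in \cite{GJZZ1}. There, by Theorem~\ref{amp}, arbitrarily small
$n$-subharmonic perturbations raise the amplitude from $\sqrt b$ to $\sqrt b+2\sum_{j=1}^{n-1}\Im\lambda_j$. The points
$\lambda_j$ cut $\Sigma^+$ into $n$ pieces of equal $|\dd p|$-length.
\end{remark}

\begin{remark}
For $k>k^*$ the cnoidal wave is spectrally stable and orbitally unstable. So the implication from spectral to orbital
stability, proved in \cite{DU} for almost all waves, does not extend to all of them. Our proof uses no growth rates,
and it gives no estimate of the time that an instability needs to develop.
\end{remark}

The proof of Theorem~\ref{main} has two parts. The first shows that an isospectral set, however singular, is
approximated in its entirety by nearby finite-gap tori. The second shows that tori with rationally independent
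frequencies are dense at all amplitudes. Section~\ref{s:fg} reviews finite-gap waves. Section~\ref{s:direct} contains the
first part. Section~\ref{s:time} contains the second part and the proofs of the theorems. Three technical proofs are
given in the Appendix.

\section{Finite-gap and elliptic waves}\label{s:fg}

Call a real monic polynomial $Q$ of degree $2g+2\ge2$ \emph{admissible} if its roots are simple and non-real. Denote
them by $z_j\in\C^+$ and $\bar z_j$, $1\le j\le g+1$. Join $\bar z_j$ to $z_j$ by disjoint arcs $\gamma_j$, symmetric
about $\R$, and surround the arcs by symmetric loops $\Gamma_j$ with disjoint interiors. Let $R=\sqrt Q\sim z^{g+1}$,
with cuts $\gamma_j$. Let $\mathcal S$ be the compact Riemann surface of $R$, with points $\infty^\pm$ at infinity.

\begin{lemma}\label{pq}
There are unique functions $p,q$, holomorphic off the cuts, and constants $p_j,q_j$, such that
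\begin{equation}\label{defpq}
p=z+O(z^{-1}),\quad q=z^2+O(z^{-1}),\qquad
\frac{p-p_j}{R},\ \frac{q-q_j}{R}\ \text{ are holomorphic inside }\Gamma_j .
\end{equation}
These functions and constants are real. With the loops fixed, they depend analytically on $Q$.
The same holds near $Q(z)(z-\lambda)^2$, where $\lambda$ is real and outside the loops, if a small loop around $\lambda$ is added.
At this polynomial, $p,q,p_j,q_j$ are those of $Q$, and the two new constants are $p(\lambda)$ and $q(\lambda)$.
\end{lemma}

\begin{proof}
Let $\phi$ be a polynomial. By Cauchy's formula, a function $f=\phi+O(z^{-1})$ for which $(f-f_j)/R$ is holomorphic
inside $\Gamma_j$ is given outside the loops by
\[
f=R\Bigl([\phi/R]_+-\sum_j\frac{f_j}{2\pi\ii}\oint_{\Gamma_j}\frac{\dd\zeta}{R(\zeta)(\zeta-z)}\Bigr),
\]
where $[\,\cdot\,]_+$ is the polynomial part. Conversely, this formula satisfies the conditions in the loops for any $f_j$.
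The condition at infinity is a square linear system for the $f_j$, with coefficients analytic in $Q$. If $\phi=0$, then
$\dd f$ is a holomorphic differential on $\mathcal S$ with zero periods over the loops. So $f=0$ and $f_j=0$, and the
system is invertible. At a double root $\lambda$ the condition in the loop says only that $f$ is holomorphic there and that the
new constant is $f(\lambda)$. Hence the system remains invertible. Reality follows from uniqueness.
\end{proof}

The differentials $\dd p$ and $\dd q$ are meromorphic on $\mathcal S$, with poles only at $\infty^\pm$. We define the real
number $\mu$ by $p=z+\mu/(2z)+O(z^{-2})$.

\subsection{The finite-gap Riemann--Hilbert problem}

Let $\mathcal T_Q$ be the set of traceless matrix polynomials $A(z)=-\ii\sigma_3z^{g+1}+\dots$ with $A^\sharp=-A$ and
$\det A=Q$. Let $\mathsf u(A)$ be the coefficient of $z^g$ in $A_{12}$. The equation
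\begin{equation}\label{ode}
A_x=[\mathcal L(\mathsf u(A),z),A]
\end{equation}
is a polynomial ODE for the coefficients of $A$. If $A(x)$ is its solution with $A(0)=A$, we put
$w_A(x)=\mathsf u(A(x))$. The \emph{finite-gap torus} of $Q$ is $\mathcal X_Q=\{w_A:A\in\mathcal T_Q\}$.

\begin{RHP}\label{rhp}
Given $\theta\in(\R/2\pi\Z)^{g+1}$, find a $2\times2$ matrix $O(z;\theta)$, holomorphic off the cuts, such that
$O=I+O(z^{-1})$ at infinity, $O_+=O_-\,\ii\sigma_1\e^{\ii\theta_j\sigma_3}$ on $\gamma_j$, and $O$ grows at most like an
inverse fourth root at the endpoints.
\end{RHP}

We recall the classical description of these tori \cite{IK,Pr}, \cite[Ch.~4]{BBEIM}. The Riemann--Hilbert form is that of
\cite{KS,BT}, and the connectedness of $\mathcal T_Q$ is in \cite{Pr}.

\begin{Fact}\label{torus}
RHP~\ref{rhp} has a unique solution for every $\theta$, and $\theta\mapsto A(\theta)=-\ii R\,O\sigma_3O^{-1}$ is a
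diffeomorphism onto $\mathcal T_Q$. If $\theta_j(x,t)=\theta_j^0+2p_jx+2q_jt$, then $u=\mathsf u(A(\theta(x,t)))$ solves
\eqref{nls}, and $O(z;\theta(x,t))\e^{-\ii(xp+tq)\sigma_3}$ solves its Lax pair. Adding $\beta$ to every $\theta_j$
multiplies $u$ by $\e^{-\ii\beta}$.
\end{Fact}

In particular, $A(x)$ is $1$-periodic if and only if all $p_j\in\pi\Z$. We then say that $Q$ is \emph{periodic}. In this
case $M=O\e^{-\ii p\sigma_3}O^{-1}$, so that
\begin{equation}\label{mono}
M(z;w_A)=\cos p\;I+d\,A,\qquad F=d^2Q,\qquad d=\frac{\sin p}{R},
\end{equation}
and $d$ is a real entire function by \eqref{defpq}. By Kronecker's theorem,
\begin{equation}\label{kron}
\Lim(w)=\mathcal X_Q\ \text{ for all }w\in\mathcal X_Q,\quad\text{if }q_1,\dots,q_{g+1}\text{ are rationally independent.}
\end{equation}

The following bound is known \cite{BT,Wr}. We include a short proof.

\begin{lemma}\label{height}
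$\max_{w\in\mathcal X_Q}\|w\|_{L^\infty}=\sum_j\Im z_j$.
\end{lemma}

\begin{proof}
We must maximize $|\mathsf u(A)|$, and after a phase rotation we may assume $\mathsf u(A)\ge0$. Write $A_{11}=-\ii a$ and
$A_{12}=\beta$, so that $a$ is real and $a^2+\beta\beta^*=Q$. Put $f=a+\frac{\ii}{2}(\beta+\beta^*)$ and
$f_0=\prod(z-\bar z_j)$. Then $|f/f_0|\le1$ on $\R$, hence in $\C^+$. As $y\to+\infty$,
\[
(f/f_0)(\ii y)=1+y^{-1}\Bigl(\mathsf u(A)-\sum\Im z_j\Bigr)+O(y^{-2}).
\]
This gives the upper bound. Equality holds when $\beta$ is real and $a+\ii\beta=f_0$.
\end{proof}

\subsection{The spectrum of an elliptic wave}

For the wave \eqref{ell}, the matrix $A=\mathcal B(\psi,z)+\frac{\ii}{2}\omega\sigma_3$ solves \eqref{ode}, and its
determinant is the quartic $Q$ in \eqref{dp}; see \cite[\S2]{GJZZ1}. We have $p_1\ne p_2$, since otherwise translations would
act as phase rotations and $|\psi|$ would be constant. By Fact~\ref{torus}, $\mathcal X_Q$ is therefore the orbit of $\psi$
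under translations and phase rotations. The next lemma is essentially contained in \cite{DU,GJZZ1}. It is proved in
Appendix~\ref{a:arcs}.

\begin{lemma}\label{arcs}
The polynomial $z^2-\nu^2$ has no zeros on $\Sigma^+$. If $\nu^2<0$, then $\Sigma^+$ is one arc from $z_1$ to $z_2$, and
$\int_{\Sigma^+}|\dd p|=\pi/(2\KK)$. If $\nu^2\ge0$, then $\Sigma^+$ consists of two arcs $\Sigma_j$, each going from $z_j$
to the real axis, and $\int_{\Sigma^+}|\dd p|\le\pi/(2\KK)$.
\end{lemma}

\section{Perturbation of isospectral sets}\label{s:direct}

For $w\in L^2$ put $N(x,z)=Y(x+1,z)Y(x,z)^{-1}-\Delta I$ and $N(z;w)=N(0,z)$. Since $Y^\sharp Y=I$ and $\det Y=1$,
\[
\operatorname{tr}N=0,\qquad N^\sharp=-N,\qquad \det N=F,\qquad N_x=[\mathcal L,N].
\]
On the real axis $N^\dagger N=F\,I$. Thus $F\ge0$ there, and
\begin{equation}\label{realzero}
\text{at a real zero of $F$ of order $2m$, the matrix $N$ vanishes to order $m$.}
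\end{equation}
The following standard facts (compare \cite{GK}) are proved in Appendix~\ref{a:direct}.

\begin{proposition}\label{direct}
\begin{enumerate}
\item Let $\mathcal K\subset L^2$ be compact. There is $\rho_0\in\pi(\Z+\frac12)$ such that for $w\in\mathcal K$, on
$\Omega=\{|z|>\rho_0,\ \dist(z,\pi\Z)>\frac14\}$, we have $\Delta=\cos p$ and $N=-\ii\sin p\;Z$. Here $p=p^*$ and
$Z$ are holomorphic, and $p-z\to0$ and $Z\to\sigma_3$ as $z\to\infty$ in $\Omega$, uniformly in $x$ and $w$.
The function $F$ has no zeros in $\Omega$, and exactly two in each disc $|z-\pi n|\le\frac14$ with $\pi|n|>\rho_0$.
\item If $w_\ell\rightharpoonup w$ weakly in $L^2$, then $M(\cdot\,;w_\ell)\to M(\cdot\,;w)$ locally uniformly.
\item The function $\Delta$ determines $\|w\|$, and the function $M$ determines $w$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{proper}
If $w_\ell\to w$ in $L^2$ and $v_\ell\in\Iso(w_\ell)$, then a subsequence of $v_\ell$ converges in $L^2$ to a point of $\Iso(w)$.
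\end{lemma}

\begin{proof}
We have $\|v_\ell\|=\|w_\ell\|\to\|w\|$. A weak limit $v$ lies in $\Iso(w)$, so $\|v\|=\|w\|$ and the convergence is strong.
\end{proof}

\begin{lemma}\label{ident}
Suppose that $F(\cdot\,;w)=d^2Q$, where $Q$ is admissible and $d$ is a real entire function with only real zeros.
Then $Q$ is periodic and $\Iso(w)=\mathcal X_Q$.
\end{lemma}

\begin{proof}
Choose the sign of $d$ so that $dR=\sin p$ far out in $\Omega$. For $v\in\Iso(w)$ put $A(x,z)=N(x,z;v)/d(z)$. This is entire by
\eqref{realzero}, and it equals $-\ii RZ$ on arbitrarily large circles. So it is a polynomial in $\mathcal T_Q$. The terms of order
$z^{g+1}$ in $A_x=[\mathcal L(v,z),A]$ give $v=\mathsf u(A)$. Thus $A(x)$ is a periodic solution of \eqref{ode}, so $Q$ is periodic and
$v\in\mathcal X_Q$. The reverse inclusion follows from \eqref{mono}.
\end{proof}

Call $w$ \emph{non-degenerate} if its non-real periodic eigenvalues are simple and its real ones are double. This is an open
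condition in $L^2$. Indeed, by Proposition~\ref{direct} and Hurwitz's theorem, the zeros of a nearby $F$ are either simple and
non-real or come in isolated pairs near the real axis. Such a pair is either a conjugate pair or, since $F\ge0$, a real double zero.

Let $\mathcal F$ be the set of non-degenerate $w\ne0$ with finitely many non-real periodic eigenvalues. Lemma~\ref{ident} applies
to each $w\in\mathcal F$. (There is at least one pair of non-real eigenvalues, since for $Q=1$ the same proof gives $w=0$.) We use
the following result of Kappeler and Topalov \cite[Theorems 1.1, 1.2 and Corollary 1.1]{KT}; see also \cite{KLT}.

\begin{Fact}\label{dense}
The set $\mathcal F$ is dense in $H^s$ for every $s\ge0$.
\end{Fact}

\subsection{A gluing argument}

The main step is to show that no part of $\Iso(w)$ is lost when $w$ is perturbed. We first solve the problem on a disc.

\begin{lemma}\label{local}
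Let $N$ be entire and traceless, with $N^\sharp=-N$ and $F=\det N\not\equiv0$. Let $F_\ell$ be entire, non-negative on $\R$, and
locally uniformly convergent to $F$. Given a disc centred at $0$, there are, for large $\ell$, traceless holomorphic matrices
$\widetilde N_\ell$ on this disc with $\widetilde N_\ell^\sharp=-\widetilde N_\ell$ and $\det\widetilde N_\ell=F_\ell$, such that
$\widetilde N_\ell\to N$ uniformly.
\end{lemma}

The proof is in Appendix~\ref{a:local}.

\begin{proposition}\label{lift}
Let $w_\ell\in\mathcal F$ and $w_\ell\to w$ in $L^2$. For every $v\in\Iso(w)$ there are $v_\ell\in\Iso(w_\ell)$ with $v_\ell\to v$ in $L^2$.
\end{proposition}

\begin{proof}
Write $N_\ell=N(\cdot\,;w_\ell)=d_\ell A_\ell$ with $A_\ell\in\mathcal T_{Q_\ell}$, as in \eqref{mono}. Fix a small $\eta>0$.
Apply Proposition~\ref{direct} to the compact set $\{w_\ell\}\cup\{w,v\}$. It gives a circle $|z|=\rho>2$ in $\Omega$ on which
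$|Z-\sigma_3|<\eta$ for all these potentials. Lemma~\ref{local} gives matrices $\widetilde N_\ell\to N(\cdot\,;v)$ on $|z|<\rho+1$
with $\det\widetilde N_\ell=\det N_\ell$.

We glue $\widetilde N_\ell$ inside the circle to $N_\ell$ outside. Near the circle, put
\[
Z=\frac{\ii N_\ell}{\sin p(z;w_\ell)},\qquad \widetilde Z=\frac{\ii\widetilde N_\ell}{\sin p(z;w_\ell)},\qquad
J_0=\tfrac12(I+Z\widetilde Z),\qquad J=\frac{J_0}{\sqrt{\det J_0}} .
\]
Both $Z$ and $\widetilde Z$ are traceless, square to $I$ and are fixed by $\sharp$. For large $\ell$ both are within $2\eta$ of $\sigma_3$
on the circle. Moreover $ZJ_0=J_0\widetilde Z$, and $J_0^\sharp$ is the adjugate of $J_0$. Therefore
\[
N_\ell J=J\widetilde N_\ell,\qquad J^\sharp J=I,\qquad \det J=1,\qquad |J-I|\le C\eta,
\]
with $C$ absolute.

The Cauchy projections on $L^2$ of a circle have norm one for every radius. So, for $\eta$ below an absolute constant, a Neumann
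series gives the unique solution of
\[
G_+=G_-J\ \text{ on }|z|=\rho,\qquad G_-(\infty)=I,
\]
with $G_+$ holomorphic inside and $G_-$ outside. It satisfies $|G_+-I|\le C\eta$ on $|z|\le\rho/2$. Liouville's theorem gives
$\det G_\pm=1$, and uniqueness gives $G_\pm^\sharp G_\pm=I$.

Define $\widehat N_\ell=G_+\widetilde N_\ell G_+^{-1}$ inside the circle and $\widehat N_\ell=G_-N_\ell G_-^{-1}$ outside. The two
definitions agree on the circle. So $\widehat N_\ell$ is entire and traceless, with $\widehat N_\ell^\sharp=-\widehat N_\ell$ and
determinant $d_\ell^2Q_\ell$. The zeros of $d_\ell$ are real, so $\widehat N_\ell/d_\ell$ is entire by the argument for
\eqref{realzero}. Outside the circle this quotient equals $G_-A_\ell G_-^{-1}$. It is therefore a polynomial in
$\mathcal T_{Q_\ell}$. By \eqref{mono}, $\widehat N_\ell=N(\cdot\,;v_\ell)$ for some $v_\ell\in\Iso(w_\ell)$, and by construction
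\[
\limsup_{\ell\to\infty}\ \sup_{|z|\le1}|M(z;v_\ell)-M(z;v)|\le C\eta\,\sup_{|z|\le1}|N(z;v)| .
\]
Letting $\eta\to0$ slowly with $\ell$, we get $v_\ell\in\Iso(w_\ell)$ with $M(\cdot\,;v_\ell)\to M(\cdot\,;v)$ on the unit disc.
By Lemma~\ref{proper} the sequence is precompact in $L^2$. Every limit has the monodromy of $v$, and hence equals $v$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(1)}

We use the usual conserved quantities \cite{FT,GK}. For $j\ge1$ they have the form
$\mathcal H_j(w)=\|\partial_x^jw\|^2+\mathcal R_j(w)$, where $\mathcal R_j$ is weakly sequentially continuous on $H^j$. Bounds on
$\|w\|$ and $\mathcal H_1,\dots,\mathcal H_s$ give a bound on $\|w\|_{H^s}$. On smooth potentials the $\mathcal H_j$ are determined
by $\Delta$, through the expansion of $p(\ii y)$ as $y\to+\infty$.

Let $w\in H^s$ and $v\in\Iso(w)$. Take $w_\ell\in\mathcal F$ with $w_\ell\to w$ in $H^s$, and take $v_\ell$ from
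Proposition~\ref{lift}. All these approximations are smooth, so $\mathcal H_j(v_\ell)=\mathcal H_j(w_\ell)$. Hence $v\in H^s$, and
$\mathcal H_j(v)\le\mathcal H_j(w)$ for $j\le s$ by weak lower semicontinuity. Exchanging $v$ and $w$ gives equality.

Now let $w_\ell\to w$ in $H^s$ be arbitrary, and let $v_\ell\in\Iso(w_\ell)$ converge to $v\in\Iso(w)$ in $L^2$. Then $v_\ell$ is
bounded in $H^s$ and $\mathcal H_s(v_\ell)\to\mathcal H_s(v)$. So $v_\ell\to v$ in $H^s$. Consequently Lemma~\ref{proper} and
Proposition~\ref{lift} hold with $H^s$ in place of $L^2$.

They show that $\Iso(w)$ is compact in $H^s$, and that $\Iso(w_\ell)\to\Iso(w)$ in the Hausdorff metric whenever $w_\ell\to w$ with
$w_\ell\in\mathcal F$. For a general sequence $w_\ell\to w$, use this to choose $\widetilde w_\ell\in\mathcal F$ within $1/\ell$ of
$w_\ell$, with $\Iso(\widetilde w_\ell)$ within $1/\ell$ of $\Iso(w_\ell)$. Continuity follows. Finally, $\Iso(w)$ is a Hausdorff
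limit of tori, so it is connected. \qed

\section{Time evolution}\label{s:time}

\subsection{Non-resonant tori are dense}

We study the frequencies $q_j$ as functions of $Q$. A dot denotes the derivative, at fixed $z$, in a direction $\dot Q$.
The deformations that keep the $p_j$ fixed are the isoperiodic deformations of \cite{GSch}. Lemmas~\ref{wronsk} and \ref{rigid}
adapt an idea of Krichever for the Korteweg--de Vries equation \cite{Kr,BK}.

\begin{lemma}\label{wronsk}
Let $Q$ be the polynomial of some $w\in\mathcal F$.
\begin{enumerate}
\item The map $Q\mapsto(p_j)$ is a submersion at $Q$. So the periodic polynomials near $Q$ form a manifold $\mathcal P$ of dimension $g+1$.
\item If $\dot p_j=0$ and $\dot q_j=-c$ for all $j$, then
\begin{equation}\label{W}
\dot p\,q'-(\dot q+c)\,p'=\dot\mu-c .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Inside $\Gamma_j$ write $p=p_j+Rh$. If all $\dot p_j=0$, then
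\begin{equation}\label{loc}
R\dot p=\tfrac12\dot Qh+Q\dot h,\qquad Rp'=\tfrac12Q'h+Qh' .
\end{equation}
So $R\dot p$ is entire, and it is a real polynomial of degree at most $g$. The roots of $Q$ are simple zeros of $F=\sin^2(Rh)$, so $h$
does not vanish at them. Hence $\dot p=0$ forces $\dot Q$ to vanish at $2g+2$ points, that is, $\dot Q=0$. The kernel of
$\dot Q\mapsto(\dot p_j)$ thus has dimension at most $g+1$, which proves the first claim.

For the second claim, $R(\dot q+c)$ and $Rq'$ are also of the form \eqref{loc}, with another function in place of $h$. In
$Q\,[\dot p\,q'-(\dot q+c)p']$ the terms containing $\dot QQ'$ cancel, and the others are divisible by $Q$. So the left side of
\eqref{W} is entire. Its limit at infinity is $\dot\mu-c$.
\end{proof}

\begin{lemma}\label{rigid}
An admissible $Q$ is determined by the germ of $\kappa=\dd q/\dd p$, as a function of $p$, at $p=\infty$.
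\end{lemma}

\begin{proof}
The functions $\kappa$ and $\kappa_1=\dd\kappa/\dd p$ are meromorphic on $\mathcal S$. We claim that they generate its function field.
The subfield that they generate defines a covering $\chi:\mathcal S\to\mathcal S_1$, and $\dd p=\dd\kappa/\kappa_1$ is pulled back from
$\mathcal S_1$. So every point of the fibre through $\infty^+$ is a pole of $\dd p$. The point $\infty^-$ is not in this fibre, because
$\kappa_1(\infty^\pm)=\pm2$. Also $\chi$ is unramified at $\infty^+$, because $\kappa\sim2z$ has a simple pole there. Hence $\chi$ has degree one.

Suppose that $Q$ and $\widehat Q$ give the same germ. Expansion at $\infty^+$ in the coordinate $1/p$ identifies both function fields with
the same field of germs. This gives an isomorphism $\mathcal S\to\widehat{\mathcal S}$ that preserves $\infty^+$ and preserves $p$ near
$\infty^+$. It therefore preserves $\dd p$ and its other pole $\infty^-$. Since $\dd p=\pm(1+O(z^{-2}))\dd z$ at $\infty^\pm$, the
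difference of the two functions $z$ has no poles. It vanishes at $\infty^+$, so it is zero. Thus $Q=\widehat Q$.
\end{proof}

Let $\mathcal D$ be the set of $w\in\mathcal F$ whose frequencies $q_j$ are rationally independent.

\begin{proposition}\label{nonres}
The set $\mathcal D$ is dense in $H^s$ for every $s\ge0$.
\end{proposition}

\begin{proof}
By Fact~\ref{dense} it suffices to approximate a given $w\in\mathcal F$. Let $Q$ be its polynomial.

\emph{Step 1: it is enough to approximate $Q$.}
Let $Q_\ell$ be admissible and periodic, and let $Q_\ell$ converge to $Q$, or to $Q(z)(z-\lambda)^2$ with $\lambda\in\R$. Any
$A_\ell\in\mathcal T_{Q_\ell}$ are bounded, because $A_\ell^\dagger A_\ell=Q_\ell I$ on $\R$. Along a subsequence they converge to $A$, or to
$(z-\lambda)A$, with $A\in\mathcal T_Q$. By \eqref{ode}, $w_{A_\ell}\to w_A\in\Iso(w)$ with all derivatives. Non-degeneracy is open, so
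$w_{A_\ell}\in\mathcal F$ for large $\ell$, and $\Iso(w_{A_\ell})=\mathcal X_{Q_\ell}$. By Theorem~\ref{main}(1), $w$ is then a limit in
$H^s$ of points of these tori.

\emph{Step 2: the map $\Phi=(q_j+\mu)_j:\mathcal P\to\R^{g+1}$ has invertible differential on a dense set.}
The rank of $\dd\Phi$ is locally constant on a dense open set. If it were less than $g+1$ at a point of this set, then $\Phi$ would be
constant along a non-constant curve in $\mathcal P$. Along this curve \eqref{W} holds with $c=\dot\mu$, which gives
$\dot q+\dot\mu-q'\dot p/p'=0$. This says that $q+\mu$, as a function of $p$ near infinity, does not change along the curve. That
contradicts Lemma~\ref{rigid}.

By Step 1 we may now assume that $\dd\Phi$ is invertible at $Q$. If the differential of $(q_j):\mathcal P\to\R^{g+1}$ is also invertible
at $Q$, we are done, since rationally independent vectors are dense. Otherwise there is a non-zero tangent vector $X$ to $\mathcal P$ with
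all $\dot q_j=0$. It has $\dot\mu\ne0$, and we normalize it by $\dot\mu=1$. By \eqref{W},
\begin{equation}\label{X}
\dot p\,q'-\dot q\,p'=1\quad\text{in the direction }X .
\end{equation}
In this case we open one more gap.

\emph{Step 3: opening a gap.}
Choose a large real $\lambda$ with $p(\lambda)\in\pi\Z$ and $p'(\lambda)\ne0$. Consider the family
\[
\widetilde Q=Q(z)\bigl((z-\lambda)^2+\epsilon\bigr),
\]
with $2g+4$ real parameters $(Q,\lambda,\epsilon)$ near the chosen values and $\epsilon=0$. Denote the two new constants of Lemma~\ref{pq} by
$p_*,q_*$.

Put $\xi=1/(2(z-\lambda))$. Let $X_1$ be the direction with $\dot\epsilon=1$ and $\dot\lambda=0$, in which $\dot Q$ is the real
polynomial of degree at most $2g+1$ that agrees with $\xi Q'$ at the roots of $Q$. (This is a Schiffer variation.) We claim that in the
direction $X_1$
\begin{equation}\label{schiffer}
\dot p=\xi p',\qquad \dot q=\xi q'-1,\qquad \dot p_j=0,\qquad \dot q_j=-1\qquad(1\le j\le g+1).
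\end{equation}
To see this, differentiate \eqref{defpq} for $\widetilde Q$. We find that $\dot p=O(z^{-1})$, and that
\[
\frac{1}{(z-\lambda)R}\Bigl[\dot p-\dot p_j-\Bigl(\frac{\dot Q}{2Q}+\frac1{2(z-\lambda)^2}\Bigr)(p-p_j)\Bigr]
\]
is holomorphic inside each loop, including the new one, where $j=*$. By the uniqueness in Lemma~\ref{pq}, these conditions determine
$\dot p$ and the constants. So we only have to check them for $\dot p=\xi p'$.

Inside an old loop write $p=p_j+Rh$ and take $\dot p_j=0$. The bracket divided by $R$ is
\[
\xi h'+\frac{\xi Q'-\dot Q}{2Q}\,h-\frac{h}{2(z-\lambda)^2},
\]
which is holomorphic. Inside the new loop the two poles at $\lambda$ in the bracket cancel, and $\dot p_*$ can be chosen so that the bracket
vanishes at $\lambda$. The check for $q$ is the same; the constant $-1$ is needed to make $\xi q'-1=O(z^{-1})$. This proves \eqref{schiffer}.

\emph{Step 4: the enlarged frequency map is invertible.}
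At $\epsilon=0$ we have $p_*=p(\lambda)$ and $q_*=q(\lambda)$. Moving $\lambda$ changes only these two constants, and $p'(\lambda)\ne0$.
Together with Lemma~\ref{wronsk}(1), this shows that $(p_j,p_*)$ is a submersion. Let $\widetilde{\mathcal P}$ be its level set through our
point; it has dimension $g+2$. The vector $X_1$, and every tangent vector to $\mathcal P$, becomes tangent to $\widetilde{\mathcal P}$
after adding a multiple of $\partial_\lambda$. This addition does not change the $\dot q_j$.

The tangent vectors to $\mathcal P$ realize every value of $(\dot q_j+\dot\mu)_j$, and $X_1$ realizes $\dot q_j=-1$. Together they realize
every value of $(\dot q_j)_j$. The vector $X$ has $\dot q_j=0$ and, by \eqref{X},
\[
\dot q_*=\Bigl(\dot q-\frac{q'\dot p}{p'}\Bigr)(\lambda)=-\frac1{p'(\lambda)}\ne0 .
\]
Hence $(q_j,q_*)$ are local coordinates on $\widetilde{\mathcal P}$. Since $\dot\epsilon=1$ along $X_1$, our point lies in the closure of the
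open subset $\{\epsilon>0\}$ of $\widetilde{\mathcal P}$. On this subset $\widetilde Q$ is admissible and periodic. So $Q(z)(z-\lambda)^2$
is a limit of admissible periodic polynomials with rationally independent frequencies. Step 1 finishes the proof.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $\mathcal G_m$ be the set of $w\in H^s$ for which there are finitely many times $t_i\ge m$ such that the Hausdorff distance from
$\{S_{t_i}w\}$ to $\Iso(w)$ is less than $1/m$. This set is open, by part (1) and the continuity of the flow. It contains $\mathcal D$,
by \eqref{kron} and Lemma~\ref{ident}. By Proposition~\ref{nonres}, $\mathcal G=\bigcap_m\mathcal G_m$ has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (1), necessity holds because $\Delta$ is conserved and continuous. For sufficiency take $w_\ell\in\mathcal D$ with $w_\ell\to u_0$. Then
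$\Lim(w_\ell)\to\Iso(u_0)\ni u_1$, which gives the times $t_\ell$. Statement (2), and necessity in (3), follow from (1). Sufficiency in
(3) follows from Theorem~\ref{main}(1), because the orbit of $w$ lies in $\Iso(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{amp}]
Let $\lambda_n^\pm$ be the two eigenvalues near $\pi n$. By \cite{GK01}, for each bounded subset of $H^1$ there is $n_0$ such that
$\sum_{|n|\ge n_0}n^2|\lambda_n^+-\lambda_n^-|^2$ is bounded on that subset. Here $|\lambda_n^+-\lambda_n^-|=2|\Im\lambda_n^\pm|$. So the tails
of the series $\Lambda$ are uniformly small, and Hurwitz's theorem shows that $\Lambda$ is finite and continuous on $H^1$.

The function $w\mapsto\max_{v\in\Iso(w)}\|v\|_{L^\infty}$ is continuous on $H^1$ by Theorem~\ref{main}(1). It equals $\Lambda$ on the dense set
$\mathcal F$, by Lemmas~\ref{height} and \ref{ident}. Therefore
\begin{equation}\label{max}
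\max_{v\in\Iso(w)}\|v\|_{L^\infty}=\Lambda(w)\qquad\text{for all }w\in H^1 .
\end{equation}
The remaining statements follow from \eqref{max} and Theorem~\ref{main}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{fg}]
Let $\mathcal X=\mathcal X_Q$, so that $F=d^2Q$ by \eqref{mono}. If the non-real zeros of $F$ are simple, then $d$ has only real zeros. By
Lemma~\ref{ident}, $\mathcal X$ is an isospectral set, and so it is stable.

Otherwise $d$ has a zero in $\C^+$, and $\Lambda>\sum_j\Im z_j$ on $\mathcal X$. By \eqref{max} and Lemma~\ref{height}, some $u_1$ is isospectral to
the points of $\mathcal X$ but does not lie in $\mathcal X$. Put $\varepsilon_0=\frac12\dist_{L^2}(u_1,\mathcal X)>0$. If $w\in\mathcal D$ is close
enough in $H^s$ to a point of $\mathcal X$, then $\Lim(w)$ contains a point within $\varepsilon_0$ of $u_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{elliptic}]
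A Galilean transformation and a scaling turn $n$-subharmonic perturbations into $1$-periodic ones. They preserve orbital stability, and they act
on $z$ by a real affine map. In the original variable, \eqref{mono} gives
\[
F=\sin^2\bigl(2n\KK\,(p(z)-p_1)\bigr).
\]
So the zeros of $F$ in $\C^+$ lie on $\Sigma^+$. By Lemma~\ref{arcs}, the zeros $z_1,z_2$ are simple, all other zeros in $\C^+$ are double, and
$p$ is strictly monotone along each arc of $\Sigma^+$. Each arc starts at a zero $z_j$. Hence an arc contains a double zero exactly when its
$|\dd p|$-length exceeds $\pi/(2n\KK)$. Theorem~\ref{fg} and Lemma~\ref{arcs} now give (1) and (2).

For the cnoidal wave $\nu^2=(2\EE-\KK)/(4\KK)$, and $n=2$. If $2\EE<\KK$, the wave is unstable by (1). If $2\EE\ge\KK$, the reflection
$z\mapsto-\bar z$ exchanges $\Sigma_1$ and $\Sigma_2$. So each has $|\dd p|$-length at most $\pi/(4\KK)$, and the wave is stable by (2).
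\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{arcs}}\label{a:arcs}

Suppose that $z_j^2=\nu^2$. Then $z_j$ is purely imaginary, so $b=1$. In that case the period of $\dd p$ around $[\bar z_1,z_1]$ vanishes, which
forces the zeros of $z^2-\nu^2$ into the open segment $(\bar z_1,z_1)$. This is a contradiction. So exactly one arc of the level set $\Im p=0$
leaves each branch point.

The function $|\Im p|$ is single-valued and continuous on $\C$, and it is harmonic where it is positive. By the maximum principle its zero set
contains no closed curve. Near infinity this zero set is the real axis. Hence $\Sigma^+$ is a finite forest. Its only free ends in $\C^+$ are
$z_1$ and $z_2$, and it can branch only at $\pm\nu$. The integral of $\dd p$ from $z_1$ to $z_2$, along a simple path in the closed upper half-plane,
is half of a period and equals $\pm\pi/(2\KK)$ \cite[\S2.1]{GJZZ1}.

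If $\nu^2<0$, no edge meets $\R$. A forest with two free ends is an arc, and it cannot pass through a zero of $\dd p$, where four edges would meet.
Along this arc $p$ is real and monotone.

If $\nu^2\ge0$, exactly two edges leave $\R$ upwards, from $\nu$ and $-\nu$. They cannot meet again, so they end at $z_1$ and $z_2$. The function $p$
is monotone along the path formed by these two arcs and the segment between $\pm\nu$. At the corners this follows from
$p-p(\pm\nu)\sim\text{const}\cdot(z\mp\nu)^2$, or from $p-p(0)\sim\text{const}\cdot z^3$ if $\nu=0$. The total $|\dd p|$-length of this path is
therefore $\pi/(2\KK)$. \qed

\subsection{Proof of Proposition \ref{direct}}\label{a:direct}

For $\dist(z,\pi\Z)>\frac14$ let $T_z=(2\ii z-\partial_x)^{-1}$ on $\T$. Then
\[
\|T_zf\|_{L^\infty}\le\sum_n\frac{|\hat f(n)|}{2|z-\pi n|}\le C\|f\| .
\]
By approximation with trigonometric polynomials, $\|T_zf\|_{L^\infty}\to0$ as $z\to\infty$, uniformly for $f$ in compact sets. So, for large
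$\rho_0$ and $z\in\Omega$, the contraction principle solves the Riccati equation $r=T_z(\bar w+wr^2)$. The solution is periodic in $x$ and
holomorphic in $z$, and $\|r\|_{L^\infty}\le2\|T_z\bar w\|_{L^\infty}$.

Put $\varphi=-\ii zx+\int_0^xwr$. The vector $\e^{\varphi}(1,r)^T$ solves $W_x=\mathcal LW$, and so does $\e^{\varphi^*}(-r^*,1)^T$. Thus
\begin{equation}\label{Y}
Y(x)=V(x)\begin{pmatrix}\e^{\varphi}&0\\0&\e^{\varphi^*}\end{pmatrix}V(0)^{-1},\qquad
V=\begin{pmatrix}1&-r^*\\r&1\end{pmatrix}.
\end{equation}
Set $p=z+\ii\int_0^1wr$ and $Z=V\sigma_3V^{-1}$. From $\det M=1$ we get $p^*=p$. The formulas in (1) follow, and Rouch\'e's theorem, applied to
$\sin^2p$ and $\sin^2z$, counts the zeros.

For (2), the functions $Y(\cdot,z;w_\ell)$ are bounded in $H^1(0,1)$, locally uniformly in $z$. Any uniform limit solves the integral equation with
potential $w$. Montel's theorem gives local uniformity in $z$.

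For (3), take $z=\ii y$ with $y\to+\infty$. The operators $2\ii zT_z$ are contractions of $L^2$ and converge strongly to the identity. So
$2\ii zr\to\bar w$ in $L^2$, and $2z(p-z)\to\|w\|^2$. Since $p$ is the only solution of $\cos p=\Delta$ close to $z$, the discriminant determines
$\|w\|$. Finally, if $w_1$ and $w_2$ have the same $M$, then they have the same $V(0)$. By \eqref{Y}, the entire function
$Y(x,z;w_1)Y(x,z;w_2)^{-1}$ tends to $I$ on the circles $|z|=\pi(n+\frac12)$. It is therefore equal to $I$, and $w_1=w_2$. \qed

\subsection{Proof of Lemma \ref{local}}\label{a:local}

We start with a scalar statement. Let $D$ be a closed disc centred at $0$, and let $\beta$ be entire with no zeros on $\partial D$. Let $f_\ell$ be
real entire functions, non-negative on $D\cap\R$, that converge locally uniformly to $\beta\beta^*$. Then $f_\ell=\beta_\ell\beta_\ell^*$ on $D$ for
large $\ell$, with $\beta_\ell$ holomorphic and $\beta_\ell\to\beta$ uniformly.

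Indeed, write $\beta=Pe$, where $P$ is a monic polynomial with roots in $D$ and $e$ has no zeros in $D$. By Hurwitz's theorem the zeros of $f_\ell$
in $D$ converge to those of $PP^*$. They are symmetric about $\R$, and the real ones have even order. So they can be divided into the roots of $P_\ell$
and of $P_\ell^*$, where $P_\ell$ is monic and $P_\ell\to P$. The quotient $f_\ell/(P_\ell P_\ell^*ee^*)$ is real and tends to $1$ on $\partial D$, hence
on $D$. We take for $\beta_\ell$ the product of $P_\ell e$ and the principal square root of this quotient.

Now choose $\rho$ larger than the radius of the given disc, with $F(\pm\rho)\ne0$. Write $N=\delta N_0$, where $\delta$ is a real monic polynomial with
roots in $(-\rho,\rho)$ and $N_0\ne0$ on $[-\rho,\rho]$. The smooth curves $\pm N_0/\sqrt{\det N_0}$, for $z\in[-\rho,\rho]$, do not cover the unit
sphere of $\mathfrak{su}(2)$. So, after conjugation by a constant matrix in $SU(2)$, we may assume that
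\[
N_0=\begin{pmatrix}\ii a&\beta\\-\beta^*&-\ii a\end{pmatrix},\qquad a^*=a,\qquad \beta\ne0\ \text{ on }[-\rho,\rho].
\]
Dividing the zeros of $F_\ell$ near the roots of $\delta$ as above, we get $F_\ell=\delta_\ell\delta_\ell^*F_{0,\ell}$. Here the $\delta_\ell$ are
polynomials tending to $\delta$, and $F_{0,\ell}\to a^2+\beta\beta^*$ locally uniformly. In particular $F_{0,\ell}>a^2$ on $[-\rho,\rho]$ for large $\ell$.

Put $a_\ell=\frac12(\delta_\ell+\delta_\ell^*)a$. Then $a_\ell^2\le|\delta_\ell|^2a^2\le F_\ell$ on $[-\rho,\rho]$, and
$F_\ell-a_\ell^2\to(\delta\beta)(\delta\beta)^*$. Apply the scalar statement on a disc of radius slightly less than $\rho$ whose boundary avoids the zeros
of $\delta\beta$. It gives $F_\ell-a_\ell^2=\beta_\ell\beta_\ell^*$ with $\beta_\ell\to\delta\beta$. The matrices
\[
\widetilde N_\ell=\begin{pmatrix}\ii a_\ell&\beta_\ell\\-\beta_\ell^*&-\ii a_\ell\end{pmatrix}
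\]
have the required properties. \qed

\end{document}
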